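\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\GG}{\mathbf G}
\newcommand{\RR}{\mathbf R}
\newcommand{\hh}{\mathrm H}
\newcommand{\CC}{\mathrm C}
\newcommand{\LL}{\mathscr L}
\newcommand{\TT}{\mathscr T}
\newcommand{\OO}{\mathscr O}
\newcommand{\XX}{\mathscr X}
\newcommand{\YY}{\mathscr Y}
\newcommand{\fa}{\mathfrak a}
\newcommand{\se}{\subseteq}
\newcommand{\sm}{\setminus}
\newcommand{\vn}{\varnothing}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\mathrm{dist}}

\begin{document}
\title[Unbounded cocycles on semi-simple groups]{Vanishing below twice the rank for unbounded cocycles on semi-simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

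\begin{abstract}
Let $G$ be a semi-simple group of rank $r$ over arbitrary local fields. Monod proved that its bounded cohomology with non-trivial unitary coefficients vanishes in degrees $n<2r$. We replace boundedness by polynomial growth. Given a spectral gap, which is automatic for simple groups of higher rank, an $n$-cocycle of growth exponent $\alpha$ has a primitive of the same exponent whenever $n+2\alpha<2r$ or $n<r$. This range is optimal for every $G$ and every $0<\alpha<r/2$, and for all $\alpha>0$ over non-Archimedean fields.
\end{abstract}
\maketitle

\section{Introduction and statement of the results}

\subsection{Motivation}
Two vanishing theorems hold for the non-trivial unitary representations of a simple group of rank $r$. Continuous cohomology vanishes below $r$, by Borel--Wallach~\cite{BW}, Zuckerman~\cite{Zu} and Casselman~\cite{Ca}; see~\cite{BS,BBBS} for extensions to lattices and to Banach coefficients. Bounded cohomology vanishes below $2r$, by Monod~\cite{M}, who later also settled the case of trivial coefficients over non-Archimedean fields~\cite{Mflat}. We show that these two ranges are the extreme cases of one statement, in which each half-unit of growth allowed to the cocycles costs one degree.

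Cohomology with a prescribed growth exponent has been considered for instance by Meyer~\cite{Me} and L\'opez Neumann--Paucar~\cite{LP}, in order to compare it with ordinary cohomology when the exponent is large. The idea of trading degree for growth on semi-simple groups appears in~\cite[Problem~P]{Micm}, in connection with Klingler's cocycle of degree $r$~\cite{Kl}; the growth of that cocycle was studied by Dumont~\cite{Du}. For simple groups of higher rank, we know of no earlier vanishing theorem for cocycles of positive exponent throughout the degrees $r\le n<2r$.

\subsection{Semi-simple groups}
Let $G$ be a compactly generated locally compact group with a word length $|\cdot|$ and let $(\pi,V)$ be a unitary representation, always assumed continuous and separable. For $\alpha\ge0$, let $\CC^n_\alpha(G;V)$ be the space of continuous equivariant maps $f\colon G^{n+1}\to V$ of \emph{exponent $\alpha$}, meaning that for some $C$
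$$\|f(g_0,\dots,g_n)\|\ \le\ C\big(1+\max_{i,j}|g_i^{-1}g_j|\big)^\alpha .$$
The homogeneous coboundary makes this a complex, with cohomology $\hh^\bullet_\alpha(G;V)$. For $\alpha=0$ this is continuous bounded cohomology.

\begin{theorem}\label{thm:simple}
Let $k$ be a local field, $\GG$ a connected simply connected almost $k$-simple group of $k$-rank $r\ge2$, and $V$ a unitary representation of $\GG(k)$ without non-zero invariant vectors. For every $\alpha\ge0$,
$$\hh^n_\alpha(\GG(k);V)=0\qquad\text{if \ $n+2\alpha<2r$ \ or \ $n<r$.}$$
\end{theorem}

From now on, $G$ is a finite product of groups $\GG_i(k_i)$, where $k_i$ is a local field and $\GG_i$ is connected, simply connected, almost $k_i$-simple and $k_i$-isotropic. The sum of the ranks is denoted by $r$. We say that $V$ has a \emph{strong spectral gap} if no factor $\GG_i(k_i)$ has almost invariant vectors in $V$. By property~(T), the following contains Theorem~\ref{thm:simple}.

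\begin{theorem}\label{thm:main}
If $V$ has a strong spectral gap and $\alpha\ge0$, then
$$\hh^n_\alpha(G;V)=0\qquad\text{for all \ } n<n(\alpha):=\max\big(r,\,2r-\lfloor2\alpha\rfloor\big).$$
\end{theorem}

The case $\alpha=0$ is Monod's theorem, and we only treat $\alpha>0$. Monod needs no spectral gap and allows more general Banach modules; Section~\ref{sec:further} shows that both features are lost as soon as $\alpha>0$. Our second result says that the range is the right one.

\begin{theorem}\label{thm:sharp}
If $0<\alpha<r/2$, then $\hh^{n(\alpha)}_\alpha(G;L^2(G))\ne0$. If all $k_i$ are non-Archimedean, this holds for every $\alpha>0$.
\end{theorem}

Thus, for every $G$ and each degree $r<n<2r$, vanishing holds for all exponents below $r-n/2$ and fails at $r-n/2$.

\subsection{Lattices in semi-simple groups}
By~\cite{M}, the bounded real classes of degree $<2r$ on an irreducible lattice come from the ambient group. In the uniform case we obtain a lower bound for the growth of all other classes.

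\begin{corollary}\label{cor:lattice}
Let $\Gamma$ be a uniform lattice in a group $G=\GG(k)$ as in Theorem~\ref{thm:simple} and let $n+2\alpha<2r$. Every class in $\hh^n(\Gamma;\RR)$ with a representative of exponent $\alpha$ is the restriction of a continuous class of $G$. If $E$ is a unitary $\Gamma$-representation with $E^\Gamma=0$, then no non-zero class in $\hh^n(\Gamma;E)$ has a representative of exponent $\alpha$.
\end{corollary}

\subsection{Comments on the proofs}
We keep from~\cite{M} the idea of letting $G$ act on two copies of its Tits building. There, the stabilisers are disposed of by invariant means, which cannot be applied to unbounded cochains. We average instead over balls of radius $q$ in an abelian normal subgroup. When tested against regular vectors, these averages decay like $q^{-d/2}$ for a $d$-dimensional torus, and faster than any power for a unipotent group. This outweighs the growth $q^\alpha$ when $d>2\alpha$. We arrange the two buildings into a resolution whose term of degree $n\geq r$ only involves tori with $d\ge 2r-n$. It is a measurable relative of the Koszul resolution of Steinberg modules~\cite{MNP}. For the use of central elements to annihilate cohomology, compare~\cite{BRS,BBBS}.

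In order to control growth throughout, we measure a cochain at scale $p$ by an $L^p$-norm, as in extrapolation theory. This gives one primitive for each scale, and these are glued at the end.

The classes of Theorem~\ref{thm:sharp} count patterns on flats, in analogy with Brooks' quasimorphisms~\cite{Br}. The signs are given by iterated jumps across walls, as in Varchenko--Gelfand~\cite{VG}.

\section{Tame maps and Tits buildings}

\subsection{Notation}
We use the structure theory of~\cite[\S21]{Bo} factor by factor. Let $A<G$ be a maximal split torus and $P,P^-$ opposite minimal parabolics containing it, with unipotent radicals $U,U^-$. Then $L=P\cap P^-$ is the centraliser of $A$ and $L/A$ is compact. Let $(W,S)$ be the Weyl group, with length $\ell$. For $I\se S$ we have opposite parabolics $P_I\supseteq P$ and $P_I^-\supseteq P^-$, with $P_S=G$; the longest element of $W_I$ is $w_I$. Let $K$ be a good maximal compact subgroup.

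Embed each $\GG_i$ in a special linear group and let $\|\cdot\|$ be the maximum of the operator norms. We replace the word length by the quasi-isometric length $|g|=\log\max(\|g\|,\|g^{-1}\|)$, with balls $B_t=\{|g|\le t\}$. Put $\delta(g)=\|g-1\|$, so that $\delta(h^{-1}gh)\le e^{2|h|}\delta(g)$. The letters $C,c$ denote positive constants which may change from line to line and never depend on the scale parameters $p,q,t$.

\subsection{Scaled spaces}
A \emph{scaled space} is a vector space with norms $\|\cdot\|_p$, $p\ge1$, such that each function $p\mapsto\|f\|_p$ is non-decreasing and polynomially bounded. For $\gamma>0$ put
$$\|f\|_{p,\gamma}=\sup_{q\ge p}\,(p/q)^\gamma\|f\|_q\ \in[0,\infty];$$
this is non-decreasing in $p$. A linear map $T$ is \emph{tame} if for every $\gamma$ there is $C$ with $\|Tf\|_p\le C\|f\|_{p,\gamma}$ for all $f,p$. Then also $\|Tf\|_{p,\gamma}\le C\|f\|_{p,\gamma}$, so tame maps can be composed.

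Define sets of test vectors and weak norms on $V$ by
$$\TT_p=\big\{w\in V:\|w\|\le1,\ \|\pi(g)w-w\|\le e^p\delta(g)\ \ \forall g\big\},\qquad
\|v\|_p=\sup_{w\in\TT_p}|\langle v,w\rangle|.$$
Convolution with Lipschitz functions shows that $\TT_1$ spans a dense subspace. For $p\le q$ we have $\TT_p\se\TT_q\se e^{q-p}\TT_p$. Hence the $\|\cdot\|_p$ are equivalent norms; let $\hat V$ be the completion, a separable Banach space. Since $\pi(h)\TT_p\se\TT_{p+2|h|}$, the group acts continuously on $\hat V$ and
\begin{equation}\label{eq:action}
\|\pi(h)v\|_p\le\|v\|_{p+2|h|}.
\end{equation}

For a standard probability space $(X,m)$, let $\LL(X)$ be the scaled space of classes of measurable maps $f\colon X\to\hat V$ for which
$$\|f\|_p=\Big(\int_X\|f(x)\|_p^p\,dm(x)\Big)^{1/p}$$
is finite and polynomially bounded in $p$. A measurable map $\theta\colon X\to Y$ is called \emph{tame} if the image measure has a density in $L^{1+\eps}(Y)$ for some $\eps>0$. By H\"older's inequality, this property is stable under composition. A map $\kappa\colon X\to G$ has an \emph{exponential moment} if $e^{\eps|\kappa|}$ is integrable for some $\eps>0$.

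\begin{lemma}\label{lem:tame}
The following operations on the spaces $\LL$ are tame:
\begin{itemize}
\item[(i)] pull-back by a tame map $\theta$; in fact $\|f\circ\theta\|_p\le C\|f\|_{Cp}$;
\item[(ii)] integration $\LL(X\times Y)\to\LL(X)$, which increases no norm;
\item[(iii)] $f\mapsto\pi(\kappa)f$, if $\kappa$ has an exponential moment.
\end{itemize}
\end{lemma}

\begin{proof}
The first two points are the inequalities of H\"older and Jensen. For~(iii), let $X_0=\{|\kappa|\le p\}$ and $X_i=\{2^{i-1}p<|\kappa|\le2^ip\}$. Then $m(X_i)^{1/2p}\le Ce^{-c2^i}$. By~\eqref{eq:action} and Cauchy--Schwarz, $\|\pi(\kappa)f\|_p\le C\sum_ie^{-c2^i}\|f\|_{2^{i+2}p}$.
\end{proof}

\subsection{Homogeneous spaces}
Let $H<G$ be closed. The volume of $B_t$ grows at most exponentially, and by a packing argument so does the left Haar measure of $H\cap B_t$. We endow $H$ with a probability measure proportional to $e^{-b|h|}dh$, with $b$ so large that there is an exponential moment. Quotients $H/H'$ receive the image measure and products the product measure. All these are \emph{moderate} $H$-spaces, meaning that $h_*m\le e^{C(1+|h|)}m$ for $h\in H$. For a moderate $H$-space $X$, let $\LL(X)^H$ be the subspace of equivariant classes.

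\begin{lemma}\label{lem:shapiro}
Let $X$ be a moderate $H$-space.
\begin{itemize}
\item[(i)] If $\kappa\colon Y\to H$ has an exponential moment, then $(y,x)\mapsto(y,\kappa(y)x)$ is tame.
\item[(ii)] For closed $H'<H$ there is an isomorphism $\LL(X)^{H'}\cong\LL(H/H'\times X)^H$, tame in both directions and natural in $X$.
\end{itemize}
\end{lemma}

\begin{proof}
In~(i), the density is at most $e^{C(1+|\kappa(y)|)}$ and has integral one over each $\{y\}\times X$; thus it is in some $L^{1+\eps}$. In~(ii), the usual mutually inverse formulas
$$F(hH',x)=\pi(h)f(h^{-1}x),\qquad f(x)=\int_H\pi(h)^{-1}F(hH',hx)\,dm(h)$$
are tame by~(i) and Lemma~\ref{lem:tame}.
\end{proof}

\begin{lemma}\label{lem:cell}
The embedding of $G/(P_I^-\cap P_J)$ as the open conull orbit of $G/P_I^-\times G/P_J$ is tame, and so is its inverse.
\end{lemma}

\begin{proof}
Conditional expectations preserve $L^{1+\eps}$, so we may assume $I=J=\vn$.

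Consider two moderate measures on a transitive $G$-space with base point $x_0$, and set $D(x)=\inf\{|g|:gx_0=x\}$. Their relative density $\rho$ satisfies $|\log\rho(gx)-\log\rho(x)|\le C(1+|g|)$ almost everywhere, whence $|\log\rho|\le C(1+D)$ by Fubini. It therefore suffices to check that $e^{\eps D}$ is integrable for both our measures on $G/L$. The same remark shows that the measures on the compact spaces $G/P^-$ and $G/P$ are comparable to smooth positive measures.

Integrability is clear for the image of the measure on $G$. For the product measure, write a generic pair as $(kuP^-,kP)$ with $k\in K$ and $u\in U$; there $D\le C+|u|$. We thus need $uP^-\mapsto e^{\eps|u|}$ to be integrable on $G/P^-$. The entries of $u^{\pm1}$ are rational functions on this variety, which is covered by finitely many compact subsets of affine cells. The claim follows because a non-zero polynomial $R$ over a local field has $|R|^{-\eps}$ locally integrable for small $\eps$.
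\end{proof}

\subsection{The case of Tits buildings}
The following is a tame form of the Solomon--Tits theorem. The basis in its proof comes from the shelling of Coxeter complexes; compare~\cite{Bj}. Fix a probability space $X$, and view $F_I=\LL(X\times G/P_I)$ as a subspace of $F=F_\vn$. For $v\in W$ define $\theta_v(gP^-,gP)=gvP$ on the open orbit, and
$$T_vf(x,y)=\int_{G/P^-}f\big(x,\theta_v(y^-,y)\big)\,dm(y^-).$$
The map $gL\mapsto gvP$ has bounded image density, so $T_v\colon F\to F$ is tame by Lemmas~\ref{lem:tame} and~\ref{lem:cell}. We have $T_1=1$, and $T_{vs}=T_v$ on $F_{\{s\}}$. Moreover,
\begin{equation}\label{eq:descent}
T_vF\se F_I\qquad\text{if $\ell(sv)<\ell(v)$ for all $s\in I$.}
\end{equation}
Indeed, in that case $P^-\cap P_I\se vPv^{-1}$, so that $\theta_v$ factors through $G/P^-\times G/P_I$.

\begin{proposition}\label{prop:split}
There is a decomposition $F=\bigoplus_{J\se S}D_J$ with $F_I=\bigoplus_{J\supseteq I}D_J$ for all $I$. Its projections belong to the algebra generated by the $T_v$, and hence are tame.
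\end{proposition}

\begin{proof}
Write $v\le u$ if $\ell(u)=\ell(v)+\ell(v^{-1}u)$. Let $I(u)=\{s:\ell(us)<\ell(u)\}$ and let $\chi_u$ be the characteristic function of $uW_{I(u)}$. All elements of this coset are $\le u$. Hence the $\chi_u$ form a unitriangular basis of $\RR^W$, and the dual basis has the form $\chi_u^*(f)=\sum_{v\ge u}a_{u,v}f(v)$. The $|W|/2$ functions $\chi_u$ with $s\in I(u)$ are right $s$-invariant, so they span the right $s$-invariant functions. Thus $\chi^*_u$ annihilates the latter if $s\notin I(u)$. Finally, $\chi_u(1)\ne0$ exactly when $u$ is some $w_I$, so $f(1)=\sum_I\chi^*_{w_I}(f)$. In view of~\eqref{eq:descent}, the operators $e_I=\sum_va_{w_I,v}T_v$ satisfy
$$\sum_Ie_I=1,\qquad e_IF\se F_I,\qquad e_IF_J=0\ \text{ unless }J\se I.$$
On $F_I$ we therefore have $1=e_I+\sum_{J\supsetneq I}e_J$ and $e_I^2=e_I$. Set $D_I=e_IF_I$. Descending induction on $I$ gives $F_I=\sum_{J\supseteq I}D_J$, with components given by polynomials in the $e_J$. If $\sum f_J=0$ with $f_J\in D_J$ and $I$ is minimal with $f_I\ne0$, then applying $e_I$ gives $f_I=0$. So the sum is direct.
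\end{proof}

Exchanging $P$ and $P^-$ gives operators $T_v^-$ with the same properties.

\section{Complements on cohomology with growth conditions}

\subsection{Regularisation}
Let $\CC^n=\bigcup_\alpha\CC^n_\alpha(G;V)$. This is a scaled space if $\|f\|_p$ denotes the supremum of the Hilbert norm of $f$ on $B_p^{n+1}$, and $\CC^n_\alpha$ is defined by $\|f\|_p=O(p^\alpha)$.

Fix a compactly supported function $\phi\ge0$ on $G$ of Haar integral one which is Lipschitz for the matrix norm. Let $x_0,x_1,\dots$ be independent with law $\phi\,dg$. For $z\in G$ set
\begin{align*}
\sigma f(g_0,\dots,g_n)&=\mathbf E\,f(g_0x_0,\dots,g_nx_n),\\
\eta_zf(g_0,\dots,g_{n-1})&=\sum_{i=0}^{n-1}(-1)^i\,\mathbf E\,f(g_0,\dots,g_i,zg_ix_i,\dots,zg_{n-1}x_{n-1}).
\end{align*}
These operators act on $\LL(G^{\bullet+1}\times X)$ for any parameter space $X$, and
\begin{equation}\label{eq:prism}
\|\eta_zf\|_p\le C\|f\|_{C(p+|z|)}.
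\end{equation}
For $z=1$ this follows term by term from Lemmas~\ref{lem:tame}(i),(ii) and~\ref{lem:shapiro}(i). In general, translating some variables by $z$ multiplies $\|\cdot\|_q$ by at most $e^{C|z|/q}$, which is bounded for $q\ge p+|z|$. The operators $\sigma$ and $\eta_1$ preserve equivariance, they are tame on $\CC^\bullet$ as well, and $d\eta_1+\eta_1d=\sigma-1$.

\begin{proposition}\label{prop:compare}
The inclusion $\CC^\bullet\to\LL(G^{\bullet+1})^G$ is a homotopy equivalence in which all maps and homotopies are tame.
\end{proposition}

\begin{proof}
The inclusion is tame by the dyadic decomposition used for Lemma~\ref{lem:tame}(iii). It remains to see that $\sigma$ maps $\LL(G^{n+1})^G$ tamely into $\CC^n$. Write $f(x,xy_1,\dots,xy_n)=\pi(x)f'(y)$, where $f'\in\LL(G^n)$ depends tamely on $f$ by Lemma~\ref{lem:shapiro}. With Haar measures,
$$\sigma f(g_0,\dots,g_n)=\int_{G^n}\pi(\psi_y)f'(y)\,dy,\qquad \psi_y(x)=\phi(g_0^{-1}x)\prod_{i\ge1}\phi(g_i^{-1}xy_i).$$
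Suppose all $g_i\in B_p$. Then $\int\|\psi_y\|_{L^1}dy=1$, the function $\psi_y$ vanishes unless $y\in B_{Cp}^n$, and $\|\psi_y(\cdot\,h)-\psi_y\|_{L^1}\le e^{Cp}\delta(h)$. On $B^n_{Cp}$ put $\omega(y)=\|\psi_y\|_{L^1}+\mathrm{vol}(B^n_{Cp})^{-1}$. For a large enough multiple $q=C'p$, the adjoint $\pi(\psi_y)^*$ maps the unit ball of $V$ into $\omega(y)\TT_q$. Hence $\pi(\psi_y)$ maps $\hat V$ to $V$, with $\|\pi(\psi_y)v\|\le\omega(y)\|v\|_q$. The measure $\omega\,dy$ has mass $2$ and is at most $e^{Cp}m$. H\"older's inequality gives
$$\|\sigma f(g_0,\dots,g_n)\|\le\int\omega(y)\|f'(y)\|_q\,dy\le2e^{Cp/q}\|f'\|_q\le C\|f'\|_{C'p}.$$
For two nearby tuples in $B_p^{n+1}$, the kernels $\psi_y$ differ by at most some small $\eps$ in $L^1$. The same argument bounds the difference of the two values by $C(p)\,\eps\,\|f'\|_{Cp+\log(1/\eps)}$, which tends to zero with $\eps$. Thus $\sigma f$ is continuous.
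\end{proof}

\subsection{One scale at a time}
From now on we fix $\alpha>0$ and put $\beta=(\lfloor2\alpha\rfloor+1)/2>\alpha$. For a scaled space $E$, let $E^\flat$ be the vector space of sequences $(f_j)_{j\ge0}$ in $E$ such that
$$\|f_j\|_{2^j,\gamma}=O(2^{j\alpha})\qquad\text{for some }\gamma\in(\alpha,\beta).$$
This is an additive functor with respect to tame maps. It has the natural endomorphism $\Delta(f_j)=(f_{j+1}-f_j)$, whose kernel is $\{f\in E:\|f\|_p=O(p^\alpha)\}$.

\begin{lemma}\label{lem:glue}
The sequence $0\to\CC^\bullet_\alpha(G;V)\to(\CC^\bullet)^\flat\xrightarrow{\Delta}(\CC^\bullet)^\flat\to0$ is exact.
\end{lemma}

\begin{proof}
Choose continuous $G$-invariant functions $\chi_i\colon G^{n+1}\to[0,1]$ equal to $1$ on tuples of diameter $\le2^{i+1}$ and to $0$ on tuples of diameter $\ge2^{i+2}$. Given $(u_i)\in(\CC^n)^\flat$, with parameter $\gamma$, consider the locally finite sums
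$$f_j=\sum_{i<j}\chi_iu_i-\sum_{i\ge j}(1-\chi_i)u_i .$$
Then $f_{j+1}-f_j=u_j$. By equivariance, $\chi_iu_i$ is bounded everywhere by $\|u_i\|_{2^{i+2}}\le C2^{i\alpha}$. Moreover, $1-\chi_i$ vanishes on $B_q^{n+1}$ unless $2^i<q$. Since $0<\alpha<\gamma$, we get for $q\ge2^j$
$$\|f_j\|_q\le C\sum_{i<j}2^{i\alpha}+C\sum_{i\ge j}2^{i\alpha}(q/2^i)^\gamma\le C2^{j\alpha}(q/2^j)^\gamma.$$
Thus $(f_j)\in(\CC^n)^\flat$.
\end{proof}

Our complexes live in degrees $\ge0$, and \emph{acyclic} means that all cohomology vanishes, including $\hh^0$.

\begin{lemma}\label{lem:shift}
Let $0\to E\to R_0\to R_1\to\cdots$ be an exact sequence of complexes of vector spaces with $R_i$ acyclic for $i<n$. Then $\hh^j(E)=0$ for $j<n$, and $\hh^n(E)$ is naturally isomorphic to $\ker\big(\hh^0(R_n)\to\hh^0(R_{n+1})\big)$.
\end{lemma}

\begin{proof}
Let $E_i=\ker(R_i\to R_{i+1})$. For $i<n$ and all $j$, the long exact sequence gives $\hh^j(E_i)\cong\hh^{j-1}(E_{i+1})$.
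\end{proof}

\subsection{A quantitative Mautner phenomenon}
Assume that $V$ has a strong spectral gap. The following is a form of the standard exponential mixing estimate.

\begin{lemma}\label{lem:mix}
For all $v,w\in\TT_p$ and $g\in G$ we have $|\langle\pi(g)v,w\rangle|\le Ce^{p-c|g|}$.
\end{lemma}

\begin{proof}
A unitary representation of $\GG_i(k_i)$ without almost invariant vectors has a dense set of vectors whose coefficients lie in some $L^s$, $s<\infty$; see~\cite[Theorem~5.6]{GN}, and~\cite{Go} for non-Archimedean groups of rank one. Hence, for some $N$, the representation $(\pi\otimes\bar\pi)^{\otimes N}$ is tempered on each factor. The coefficients of unit spherical vectors in a tempered representation are bounded by Harish-Chandra's function~\cite{CHH}, which decays exponentially. Applying this factor by factor gives
$$\int_{K\times K}|\langle\pi(kgk')v,w\rangle|^{2N}\,dk\,dk'\le Ce^{-c|g|}.$$
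Let $a=|\langle\pi(g)v,w\rangle|$. The integrand is at least $(a/2)^{2N}$ if $\delta(k^{-1}),\delta(k')\le ae^{-p}/4$. As $K$ is a bounded set of matrices, a covering argument shows that $\{k:\delta(k)\le\eps\}$ has measure at least $c\eps^{N'}$ for some $N'$ and all $\eps\le 1$. Thus $a^{2N+2N'}\le Ce^{2N'p-c|g|}$.
\end{proof}

Call a closed abelian subgroup $Z<G$ \emph{large} if its Haar measure $\mu$ satisfies
$$\mu(Z\cap B_p)\le C(p/q)^{2\beta}\mu(Z\cap B_q)\qquad(1\le p\le q).$$

\begin{proposition}\label{prop:mautner}
If a closed subgroup $H<G$ has a large abelian normal subgroup $Z$, then $\big(\LL(G^{\bullet+1})^H\big)^\flat$ is acyclic.
\end{proposition}

\begin{proof}
\emph{Step 1: decay of averages.} Let $M_q$ be the average of $\pi$ over $Z\cap B_q$, a self-adjoint operator. Let $p\le q$ and $w\in\TT_p$. Then $\|M_qw\|^2$ is the expectation of $\langle\pi(z^{-1}z')w,w\rangle$ for independent uniform $z,z'\in Z\cap B_q$. The event $ip\le|z^{-1}z'|<(i+1)p$ has probability at most $C((i+1)p/q)^{2\beta}$. On it, Lemma~\ref{lem:mix} bounds the coefficient by $\min(1,Ce^{p(1-ci)})\le C'e^{-ci}$. Summing over $i$ gives $\|M_qw\|\le C(p/q)^\beta$. Since also $M_qw\in\TT_{3q}$ and $(q/p)^\beta\le e^{\beta q}$, we obtain $M_q\TT_p\se C(p/q)^\beta\TT_{(3+\beta)q}$. Letting $M_q$ act on the values of a function, we conclude that on every space $\LL$
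\begin{equation}\label{eq:decay}
\|M_qf\|_p\le C(p/q)^\beta\|f\|_{Cq}\quad(p\le q),\qquad \|M_qf\|_p\le\|f\|_{3p}\quad(p\ge q).
\end{equation}

\emph{Step 2: $\big(\LL(G^{\bullet+1}\times X)^Z\big)^\flat$ is acyclic if $Z$ acts trivially on $X$.} For $z\in Z$, both $\eta_z$ and $\pi(z)$ preserve $Z$-equivariance, and $d\eta_z+\eta_zd=\pi(z)\sigma-1$ on equivariant cochains. Let $\zeta_q$ be the average of $\pi(z)\eta_1-\eta_z$ over $Z\cap B_q$. By~\eqref{eq:action} and~\eqref{eq:prism},
$$d\zeta_q+\zeta_qd=1-M_q,\qquad\|\zeta_qf\|_p\le C\|f\|_{C(p+q)}.$$
Let $f$ be a cocycle with $\|f\|_{t,\gamma}\le1$, where $t\ge1$ and $\alpha<\gamma<\beta$. Put $q_i=2^it$ and
$$b=\zeta_tf+\sum_{i\ge0}\big(M_{q_i}\zeta_{q_{i+1}}-M_{q_{i+1}}\zeta_{q_i}\big)f.$$
Let $p\ge t$. By~\eqref{eq:decay}, the norm $\|\cdot\|_p$ of the $i$-th term is at most $C(p/t)^\gamma$ if $q_i\le p$, and at most $C(p/q_i)^\beta(q_i/t)^\gamma$ otherwise. So the series converges and
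$$\|b\|_p\le C\big(1+\log(p/t)\big)(p/t)^\gamma.$$
The coboundaries of the partial sums are $f-M_{q_i}f$, which tend to $f$ by~\eqref{eq:decay}. Thus $db=f$; in degree zero this reads $f=0$. For any fixed $\gamma'\in(\gamma,\beta)$ we have $\|b\|_{t,\gamma'}\le C$, uniformly in $t$. Given a cocycle $(f_j)$ in the $\flat$-complex, we apply this to each $f_j$ with $t=2^j$.

\emph{Step 3.} Let $Y=H/Z$. The homogeneous coboundary in the variables $Y$ gives a sequence of complexes
$$0\to\LL(G^{\bullet+1})^H\to\LL(G^{\bullet+1}\times Y)^H\to\LL(G^{\bullet+1}\times Y^2)^H\to\cdots$$
A Borel section of $G\to H\backslash G$ which minimises length up to $1$ provides an $H$-equivariant Borel map $\tau\colon G\to H$ with $|\tau(g)|\le2|g|+1$. The formula
$$\int_Yf\big(g_0,\dots,g_n;\tau(g_0)y,y_1,\dots,y_i\big)\,dm(y)$$
defines a contraction of the sequence in each degree $n$. It is tame by Lemmas~\ref{lem:tame} and~\ref{lem:shapiro}(i), so the sequence remains exact after applying $\flat$. For $i\ge1$, Lemma~\ref{lem:shapiro}(ii) identifies $\LL(G^{\bullet+1}\times Y^i)^H$ with $\LL(G^{\bullet+1}\times Y^{i-1})^Z$. Step~2 and Lemma~\ref{lem:shift} finish the proof.
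\end{proof}

\section{Vanishing}

\subsection{Semi-simple groups}
Let $V$ have a strong spectral gap. For $I,J\se S$ consider the subcomplexes
$$F_{I,J}=\LL\big(G^{\bullet+1}\times G/P_I^-\times G/P_J\big)^G\ \se\ F_{\vn,\vn}.$$

\begin{lemma}\label{lem:acyclic}
The complex $F_{I,J}^\flat$ is acyclic if $I\ne J$, and also if $I=J$ and $r-|I|>2\alpha$.
\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:cell} and~\ref{lem:shapiro}, $F_{I,J}$ is tamely isomorphic to $\LL(G^{\bullet+1})^H$ with $H=P_I^-\cap P_J$. By Proposition~\ref{prop:mautner} we only need a large abelian normal subgroup of $H$.

If $I=J$, the centre of $H$ contains a split torus of dimension $r-|I|\ge2\beta$. For a cocompact lattice $Z$ of this torus, $Z\cap B_p$ has cardinality comparable to $p^{r-|I|}$. So $Z$ is large.

If $I\ne J$, we may assume by symmetry that there is $s\in I\sm J$. The intersection of $P_I^-$ with the unipotent radical of $P_J$ is a closed nilpotent normal subgroup of $H$. It is non-trivial since it contains the root group of $s$. Its centre $Z\se U$ is therefore non-trivial and normal in $H$. Choose $a\in A\se H$ contracting $U$. Then $Z$ is non-discrete and conjugation by $a^{-1}$ multiplies its Haar measure by some $\lambda>1$. Since $a^{-i}B_pa^i\se B_{p+2i|a|}$, we get $\mu(Z\cap B_p)\le Ce^{-c(q-p)}\mu(Z\cap B_q)$ for $1\le p\le q$. As $q/p\le1+(q-p)$, the group $Z$ is large.
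\end{proof}

Define complexes
$$N_J=\sum_{s\in S}F_{\{s\},\vn}+\sum_{s\in J}F_{\vn,\{s\}},\qquad Q_J=F_{\vn,\vn}/N_J.$$
In degree $n$, Lemma~\ref{lem:shapiro} identifies $F_{I,J}$ with $\LL(G^n\times G/P_I^-\times G/P_J)$. The operators $T_u^-$ and $T_v$ act on different variables and commute. Proposition~\ref{prop:split} thus gives, in each degree, a decomposition with tame projections such that
\begin{equation}\label{eq:double}
F_{I,J}=\bigoplus_{I'\supseteq I,\ J'\supseteq J}D_{I',J'},\qquad Q_J\cong\bigoplus_{J'\cap J=\vn}D_{\vn,J'}.
\end{equation}
The summands need not be subcomplexes. We use the second formula to make $Q_J$ a complex of scaled spaces with tame differential.

Order $S$ and put $\eps(J,s)=(-1)^{|\{s'\in J:s'<s\}|}$. Let
$$R_i=\bigoplus_{|I|=r-1-i}F_{I,S}\quad(0\le i<r),\qquad R_{r+i}=\bigoplus_{|J|=i}Q_J\quad(0\le i\le r).$$
The inclusions $F_{I,S}\to F_{I\sm\{s\},S}$ with signs $\eps(I,s)$, the natural map $F_{\vn,S}\to Q_\vn$, and the projections $Q_{J\sm\{s\}}\to Q_J$ with signs $\eps(J,s)$ give a sequence of complexes
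\begin{equation}\label{eq:resolution}
0\to F_{S,S}\to R_0\xrightarrow{\partial}R_1\xrightarrow{\partial}\cdots\xrightarrow{\partial}R_{2r}\to0.
\end{equation}
It is exact and remains so after applying $\flat$, as one sees on each summand of~\eqref{eq:double}. Indeed, $D_{I',S}$ with $I'\ne\vn$ contributes the augmented complex of the simplex on $I'$, and $D_{\vn,J'}$ with $J'\ne S$ that of the simplex on $S\sm J'$. The summand $D_{\vn,S}$ occurs exactly in $R_{r-1}$ and $R_r$, linked by the identity. No other summand occurs.

Put $\nu=n(\alpha)-r=\max(0,r-\lfloor2\alpha\rfloor)$. The next statement contains Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:critical}
We have $\hh^n_\alpha(G;V)=0$ for $n<r+\nu$. The space $\hh^{r+\nu}_\alpha(G;V)$ is isomorphic to the space of $0$-cocycles $\Phi$ of $R_{r+\nu}$ such that $\partial\Phi=0$ and $\|\Phi\|_p=O(p^\alpha)$.
\end{theorem}

\begin{proof}
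By Lemma~\ref{lem:acyclic}, $R_i^\flat$ is acyclic for $i<r$. Let $|J|<\nu$, so that $r-|J|>2\alpha$. The same lemma shows that $F_{I,J'}^\flat$ is acyclic for all $I\se S$ and $J'\se J$. By~\eqref{eq:double}, this family of subcomplexes is closed under intersections, and intersections distribute over sums. By the Mayer--Vietoris sequence and induction on the number of terms, every sum of members of the family is acyclic. In particular $N_J^\flat$ is acyclic, and so is $Q_J^\flat=F_{\vn,\vn}^\flat/N_J^\flat$.

Thus $R_i^\flat$ is acyclic for $i<r+\nu$. Apply Lemma~\ref{lem:shift} to~\eqref{eq:resolution} and use Proposition~\ref{prop:compare}. The cohomology of $(\CC^\bullet)^\flat$ vanishes below $r+\nu$, and in that degree it is the space of $0$-cocycles of $R^\flat_{r+\nu}$ killed by $\partial$. This identification commutes with $\Delta$ by naturality. The long exact sequence of Lemma~\ref{lem:glue} now shows that $\hh^n_\alpha(G;V)$ vanishes for $n<r+\nu$ and is the kernel of $\Delta$ on that space for $n=r+\nu$.
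\end{proof}

\subsection{Lattices}
\begin{proof}[Proof of Corollary~\ref{cor:lattice}]
Choose a compactly supported continuous $\chi\ge0$ on $G$ with $\sum_{\gamma\in\Gamma}\chi(\gamma^{-1}g)=1$. To a cochain $f\colon\Gamma^{n+1}\to E$ associate
$$\tilde f(g_0,\dots,g_n)(g)=\sum_{\gamma_0,\dots,\gamma_n}f(\gamma_0,\dots,\gamma_n)\prod_i\chi(\gamma_i^{-1}gg_i).$$
This is a continuous cochain with values in the unitarily induced representation $V$. The map $f\mapsto\tilde f$ preserves the exponent and induces the Eckmann--Shapiro isomorphism from $\hh^n(\Gamma;E)$ to the continuous cohomology of $V$~\cite{Bl}. If $E^\Gamma=0$, then $V^G=0$ and Theorem~\ref{thm:simple} applies. For trivial coefficients it applies to the orthogonal complement of the constants, and the remaining component of the class comes from $G$.
\end{proof}

\section{Non-vanishing}
In this section $V=L^2(G)$ is the left regular representation, which has a strong spectral gap. We construct non-zero elements of the space described in Theorem~\ref{thm:critical}. We identify $G/L$ with the open orbit $\OO\se G/P^-\times G/P$, and endow projective varieties with the metric of a projective embedding.

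\subsection{Counting on flats}
Fix $J\se S$ and let $\YY=(G/P^-)^W\times(G/P)^{W_J}$. A point $\xi=((x_u),(y_v))$ of $\YY$ is a \emph{configuration} if $x_u,x_{us}$ have the same image in $G/P^-_{\{s\}}$ for all $s\in S$, and $y_v,y_{vs}$ have the same image in $G/P_{\{s\}}$ for all $s\in J$. Configurations form a $G$-invariant subset $\XX\se\YY$. It contains the points $\xi(g,g')=((guP^-),(g'vP))$ for $g,g'\in G$.

Let $\varphi$ be a Lipschitz function on $G/P^-\times G/P$ with compact support in $\OO$. Define functions $\Phi(x,y)$ on $G$ and $\Theta$ on $\XX$ by
$$\Phi(x,y)(h)=\varphi(h^{-1}x,h^{-1}y),\qquad\Theta(\xi)=\sum_{u\in W,\,v\in W_J}(-1)^{\ell(u)+\ell(v)}\varphi(x_u,y_v).$$

\begin{proposition}\label{prop:count}
The map $\Phi$ defines a $0$-cocycle of $F_{\vn,\vn}$. Its image $[\Phi]$ in $Q_J$ has the following properties.
\begin{itemize}
\item[(i)] $[\Phi]=0$ if and only if $\Theta(\xi(g,g'))=0$ for all $g,g'$.
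\item[(ii)] Let $0\le\nu\le r$. If $\Theta$ vanishes on every configuration fixed by a split torus of dimension $>r-\nu$, then $\|[\Phi]\|_p=O(p^{(r-\nu)/2})$. For $\nu=0$ the condition is empty.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\Lambda\cong\mathbf Z^r$ be a cocompact lattice in $A$. There is a compact set $\Omega\se G$ such that $\Phi(gP^-,gP)$ is supported in $g\Lambda\Omega$; outside $\OO$, the map $\Phi$ is zero. For $t\ge1$, the $a\in\Lambda$ for which $ga\Omega$ meets $B_t$ lie in a ball of $\Lambda$ of radius $Ct$, with $C$ independent of $g$.

Let $\Psi$ be any bounded measurable function supported in boundedly many sets $g\Lambda\Omega$. If $w\in\TT_p$, then $|w|\in\TT_p$. Applying Lemma~\ref{lem:mix} to $|w|$ and to a compactly supported Lipschitz majorant of $1_\Omega$ gives $\int_{ga\Omega}|w|\le Ce^{p-c|ga|}$. Hence $\int_{G\sm B_t}|\Psi w|\le Ce^{p-ct}$. So $\Psi1_{B_t}$ converges in $\hat V$; the limit pairs with test vectors by integration against $\Psi$, and
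\begin{equation}\label{eq:tail}
\|\Psi\|_p\le\|\Psi1_{B_{Cp}}\|_{L^2}+C\le C'p^{r/2}.
\end{equation}
In particular $\Phi$ is an equivariant element of $\LL(G/P^-\times G/P)$, that is, a $0$-cocycle. This also proves~(ii) for $\nu=0$.

By~\eqref{eq:descent}, $\Phi$ is congruent modulo $N_J$ to $\sum_{u\in W,v\in W_J}(-1)^{\ell(u)+\ell(v)}T_u^-T_v\Phi$. The values of this map are averages of the functions
$$\Psi_{g,g'}=\sum_{u,v}(-1)^{\ell(u)+\ell(v)}\Phi(guP^-,g'vP)\colon\ h\longmapsto\Theta\big(h^{-1}\xi(g,g')\big).$$
If these all vanish, then $[\Phi]=0$. Conversely, if $\Phi\in N_J$, then cancellation in pairs gives $\Psi_{g,g'}=0$ for almost all $g,g'$, and hence for all $g,g'$ by continuity. This proves~(i).

For~(ii), let $\nu\ge1$. By~\eqref{eq:tail} it suffices to show that
\begin{equation}\label{eq:goal}
\sum_{a\in B}\ \sup_{\omega\in\Omega}|\Theta(\omega^{-1}a\xi)|^2\le Ct^{r-\nu}
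\end{equation}
for all $\xi\in\XX$ and all balls $B\se\Lambda$ of radius $t\ge1$.

The Weyl translates of big cells cover $\YY$ by finitely many $A$-invariant affine charts, with coordinates $z_i$ on which $A$ acts through roots~\cite[21.20]{Bo}. By compactness, the boxes $\{\text{all }|z_i|\le e^{m_0}\}$ still cover $\YY$ for some integer $m_0\ge 1$. Consider the affine functions $a\mapsto\log|z_i(a\xi)|$ on $\Lambda$, for all charts containing $\xi$ and all coordinates with $z_i(\xi)\ne0$. Their number is bounded and their linear parts are roots. For $m\ge m_0$, let $\Lambda_m$ be the set of points at which some $\nu$ of them, with independent linear parts, take values in $[-m,m]$. Then
$$|B\cap\Lambda_m|\le Cm^\nu t^{r-\nu}.$$

Suppose $a\notin\Lambda_m$ and choose a box containing $a\xi$. The roots of the coordinates with $|z_i(a\xi)|\ge e^{-m}$ span a space of dimension $<\nu$. They are therefore trivial on a subtorus $A'<A$ of dimension $>r-\nu$, taken from a finite list. Setting the other coordinates to zero shows that $a\xi$ is within $Ce^{-m}$ of the fixed set $\YY^{A'}$.

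We now use the \L ojasiewicz inequality (\cite{Lo}; \cite{Gr} for non-Archimedean fields): on a compact subset of affine space over a local field, the distance to the non-empty zero set of finitely many polynomials $f_i$ is at most $C\max_i|f_i|^c$. Both $\XX$ and $\YY^{A'}$ are algebraic, factor by factor, so
$$\dist(\xi',\XX\cap\YY^{A'})\le C\,\dist(\xi',\YY^{A'})^c\qquad(\xi'\in\XX).$$
The functions $\Theta(\omega^{-1}\,\cdot\,)$, $\omega\in\Omega$, are uniformly Lipschitz and vanish on $\XX\cap\YY^{A'}$ by assumption. Hence $|\Theta(\omega^{-1}a\xi)|\le Ce^{-cm}$ for $a\notin\Lambda_m$. The left side of~\eqref{eq:goal} is thus at most $C\sum_me^{-2cm}m^\nu t^{r-\nu}$, as required.
\end{proof}

\subsection{The choice of signs}
Let $\fa\cong\RR^r$ be the reflection representation of $W$. We identify $W$ with the set of Weyl chambers. A face of type $J$ is an open cone of codimension $|J|$, and the chambers around it form a coset of $W_J$. Given a subspace $\fa'\se\fa$, call $f\in\RR^W$ \emph{$(J,\fa')$-constant} if $f(w)=f(ws)$ whenever $s\in J$ and the wall between $w$ and $ws$ does not contain $\fa'$.

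\begin{lemma}\label{lem:signs}
Let $1\le\nu\le r$. There are functions $\lambda_J\in\RR^W$, indexed by the $J\se S$ with $|J|=\nu$ and not all zero, such that
\begin{itemize}
\item[(i)] $\sum_{s\in J'}\eps(J',s)\lambda_{J'\sm\{s\}}=0$ whenever $|J'|=\nu+1$;
\item[(ii)] $\sum_w\lambda_J(w)f(w)=0$ whenever $f$ is $(J,\fa')$-constant with $\dim\fa'>r-\nu$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose intersections of walls $\fa=X_0\supset\cdots\supset X_{\nu-1}$, with $X_i$ of codimension $i$, and a positive side of each $X_i$ in $X_{i-1}$. For a face $\sigma$ which is open in $X_i$, define $[\sigma]\in\RR^W$ recursively. If $i=0$, it is the Dirac mass at $\sigma$. Otherwise $[\sigma]=[\sigma_+]-[\sigma_-]$, where $\sigma_\pm$ are the faces open in $X_{i-1}$ on the two sides of $\sigma$. The closure of a chamber meets $X_i$ in a single closed face. So for fixed $i$, the $[\sigma]$ are non-zero and have disjoint supports.

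Orient the faces of the Coxeter complex so that a face of type $J\sm\{s\}$ has incidence number $\eps(J,s)$ with its facet of type $J$; the origin plays the part of the empty simplex. Let $\sum_\sigma\eps_\sigma\sigma$, $\eps_\sigma=\pm1$, be the fundamental cycle of the unit sphere of $X_{\nu-1}$. Put
$$\mu_I=\sum_{\sigma\text{ of type }I}\eps_\sigma[\sigma]\quad(|I|=\nu-1),\qquad\lambda_J=\sum_{s\in J}\eps(J,s)\mu_{J\sm\{s\}}.$$
Then~(i) holds, and some $\lambda_J$ is non-zero by disjointness of supports. Group the faces $\sigma$ occurring in $\lambda_J$ according to their facet $\tau$ of type $J$. The cycle condition shows that $\lambda_J$ is a sum of terms $\pm([\sigma']-[\sigma''])$, where $\sigma',\sigma''$ are the two faces open in $X_{\nu-1}$ adjacent to $\tau$.

We check that each such term annihilates $f$ as in~(ii). Let $X_\nu$ be the span of $\tau$. The values of $f$ around $\tau$ define a locally constant function $\tilde f$ on the complement of the walls containing $\tau$. It can only jump across walls containing $\fa'$, so it is invariant under translation by $\fa'$ wherever defined. For $x\in\tau$, any vectors $v_i\in X_{i-1}\sm X_i$ and small $t>0$, the pairing of $[\sigma']-[\sigma'']$ with $f$ is
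$$\pm\sum_{\eps_1,\dots,\eps_\nu=\pm1}\eps_1\cdots\eps_\nu\,\tilde f\big(x+\eps_\nu tv_\nu+\eps_{\nu-1}t^2v_{\nu-1}+\dots+\eps_1t^\nu v_1\big).$$
Since $\dim\fa'>\dim X_\nu$, one of the $v_i$ can be chosen in $\fa'$. The sum over the corresponding $\eps_i$ vanishes.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sharp}}
Suppose first $0<\alpha<r/2$. Then $\nu=r-\lfloor2\alpha\rfloor\ge1$ and $(r-\nu)/2\le\alpha$. The group $W$ acts freely on the right of $\OO=G/L$. Let $\psi$ be a Lipschitz function supported in a small compact neighbourhood of the base point of $\OO$ and equal to $1$ at that point. For $|J|=\nu$ put
$$\varphi_J(gL)=\sum_{w\in W}\lambda_J(w)\,\psi(gw^{-1}L),$$
and let $\Phi_J,\Theta_J$ be the associated objects. The family $([\Phi_J])$ is a $0$-cocycle of $R_{r+\nu}$, killed by $\partial$ because of Lemma~\ref{lem:signs}(i). By Theorem~\ref{thm:critical}, it remains to show that it has growth $O(p^{(r-\nu)/2})$ and is non-zero.

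\emph{Growth.} Let $\xi\in\XX$ be fixed by a split torus $A'$ of dimension $>r-\nu$. Consider the finitely supported functions $z^-=\sum_u(-1)^{\ell(u)}1_{x_u}$ and $z=\sum_v(-1)^{\ell(v)}1_{y_v}$. Then
$$\Theta_J(\xi)=\sum_{gL\in G/L}\psi(gL)\sum_{w\in W}\lambda_J(w)\,z^-(gwP^-)\,z(gwP).$$
We claim that each inner sum is zero. After translating $\xi$ and conjugating $A'$, we may assume $g=1$. If some term is non-zero, then $A'$ fixes $wP^-$ and $wP$. Hence $A'<L$, and so $A'<A$; let $\fa'\se\fa$ be the corresponding subspace.

Let $w\in W$ and $s\in J$ be such that the wall between $w$ and $ws$ does not contain $\fa'$. Then $A'$ fixes only $wP$ and $wsP$ in their common fibre of $G/P\to G/P_{\{s\}}$. The function $z$ is supported on fixed points and has sum zero on each such fibre. Thus $z(wsP)=-z(wP)$, and likewise $z^-(wsP^-)=-z^-(wP^-)$. So $w\mapsto z^-(wP^-)z(wP)$ is $(J,\fa')$-constant, and Lemma~\ref{lem:signs}(ii) proves the claim. Proposition~\ref{prop:count}(ii) now gives the growth bound.

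\emph{Non-triviality.} Choose $J,w$ with $\lambda_J(w)\ne0$. For $v\ne1$, the stabiliser of $vP$ in $U$ is a null set. Since $U$ preserves Bruhat cells, there is $n\in U$ with $nvP\notin WP/P$ for all $v\ne1$. Choose $n^-\in U^-$ similarly. In the configuration $\xi=\xi(wn^-,wn)$, the only pair $(x_u,y_v)$ in the $W$-orbit of the base point of $\OO$ is $(x_1,y_1)=wL$. If the support of $\psi$ is small enough, then $\Theta_J(\xi)=\lambda_J(w)\ne0$. Thus $[\Phi_J]\ne0$ by Proposition~\ref{prop:count}(i).

\smallskip
Suppose finally that $\alpha\ge r/2$, so that $\nu=0$, and that all $k_i$ are non-Archimedean. Let $\mathrm{St}$ be the space of locally constant functions on $G/P^-$ modulo the sum of those coming from the $G/P^-_{\{s\}}$. By Borel--Serre~\cite[\S3]{BoSe}, for each $y\in G/P$, every element of $\mathrm{St}$ has a unique representative supported in the open cell opposite to $y$. Fix a non-zero element and let $\varphi(\cdot,y)$ be these representatives. By uniqueness, $\varphi$ is invariant under a compact open subgroup, which has finitely many orbits on $G/P$. So $\varphi$ is locally constant with compact support in $\OO$.

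The sum $\sum_u(-1)^{\ell(u)}\varphi(guP^-,y)$ depends only on $g$ and on the element of $\mathrm{St}$, not on $y$. For $y=gP$ it equals $\varphi(gP^-,gP)$, so it is not identically zero. By Proposition~\ref{prop:count}, the class of $\Phi$ vanishes in every $Q_{\{s\}}$, whereas in $Q_\vn$ it is non-zero with growth $O(p^{r/2})$. Theorem~\ref{thm:critical} concludes the proof.\qed

\section{Further considerations}\label{sec:further}

\subsection{On the hypotheses}
The spectral gap cannot be omitted from Theorem~\ref{thm:main}. Let $r=1$ and let $V$ have almost invariant vectors but no non-zero invariant ones. For $\alpha>0$, the coboundary from $V$ to the Banach space of $1$-cocycles of exponent $\alpha$ is injective and bounded, but not bounded below. By the open mapping theorem, $\hh^1_\alpha(G;V)\ne0$.

No positive exponent works for all the semi-separable Banach modules of~\cite{M}. Let $G=\mathbf{SL}_2(\mathbf Q_p)$ and let $V$ be the $\ell^s$-space on the oriented edges of its tree, $1<s<\infty$. The signed characteristic functions of geodesic segments form an unbounded $1$-cocycle of exponent $1/s$. Hence $\hh^1_{1/s}(G;V)\ne0$.

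The restriction on the fields in the second part of Theorem~\ref{thm:sharp} is also needed. For $m\ge2$, the rank one group $\mathbf{Sp}(m,1)$ has property~(T), so its $\hh^1_\alpha$ vanishes for all $\alpha$ and all unitary coefficients.

\subsection{A question on lattices}
Corollary~\ref{cor:lattice} gives no control on the growth of primitives on $\Gamma$. Such control would require working with $L^\infty$-induced modules, to which the orthogonality argument of Proposition~\ref{prop:mautner} does not apply. We do not know whether $\hh^n_\alpha(\Gamma;E)$ itself vanishes in the whole range $n+2\alpha<2r$.

\end{document}
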